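# Simple Lie algebras with an ad-nilpotent element

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a simple Lie algebra of characteristic zero containing a nonzero ad-nilpotent element is either finite-dimensional over its centroid or is one of Herstein's Lie algebras $[R,R]/Z$, $[K,K]/Z$ of a simple associative algebra $R$. No grading, chain condition or local finiteness is assumed. The same conclusion holds over infinite fields of characteristic $p>7$ for simple Lie algebras generated by elements $a$ with $(\operatorname{ad}a)^{(p+1)/2}=0$.

## 1. Introduction

Which simple Lie algebras come from associative algebras? The Kostrikin–Strade–Benkart theorem recognizes the classical finite-dimensional algebras by means of an ad-nilpotent element (see [Be]). The principal infinite-dimensional results of this kind are the following.

* Zelmanov [Z2] classified simple Lie algebras with a nontrivial finite $\mathbb Z$-grading. Such gradings can be produced from von Neumann regular elements or from abelian inner ideals of finite length [DFGG, FGGN, FL].
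* Bahturin, Baranov and Zalesski [BBZ] classified simple Lie subalgebras of locally finite associative algebras over algebraically closed fields of characteristic zero. Baranov and Rowley [BR] characterized these algebras by the existence of proper inner ideals.
* Addressing a question of Zalesski, Hennig [Hen] treated simple locally finite Lie algebras over algebraically closed fields of characteristic $p$. She assumes either local nondegeneracy together with an ad-nilpotent element of index less than $p$, or an algebraic adjoint representation with a non-nilpotent operator of degree $d$, where $p>2d-2$.

All these hypotheses lead to idempotents or finite gradings, and an ad-nilpotent element alone does not supply idempotents. Indeed, there are simple rings with an element $a\neq0$, $a^2=0$, and no nontrivial idempotents [ZN, S]. The elements $ara=-\frac12[a,[a,r]]$ are then ad-nilpotent in $[R,R]$. We show that the classification holds nevertheless.

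**Theorem 1.** *Let $L$ be a simple Lie algebra over a field $F$. Assume either that*

* *$\operatorname{char}F=0$ and $L$ contains a nonzero ad-nilpotent element, or that*
* *$F$ is infinite of characteristic $p>7$ and $L$ is generated by elements $a$ with $(\operatorname{ad}a)^{(p+1)/2}=0$.*

*Then one of the following holds.*

1. *$L\cong[R,R]/([R,R]\cap Z(R))$ for a simple associative algebra $R$.*
2. *$L\cong[K,K]/([K,K]\cap Z(R))$, where $K$ is the space of skew elements of a simple associative algebra $R$ with involution.*
3. *$L$ is finite-dimensional over its centroid, of type $G_2,F_4,E_6,E_7,E_8$ or $D_4$.*

An element $x$ is a *Jordan element* if $(\operatorname{ad}x)^3=0$. It has an associated Jordan algebra $L_x$. The first step of the proof is of independent interest.

**Theorem 2.** *If $L$ is as in Theorem 1, then $L_x$ is simple for every nonzero Jordan element $x$.*

Theorem 1 also removes local finiteness from the problem studied in [BBZ] and [Hen].

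**Corollary 3.** *Let $L$ be a simple Lie algebra over an algebraically closed field. The conclusion of Theorem 1 holds in each of the following cases.*

(a) *The characteristic is zero and $\operatorname{ad}a$ is algebraic for some $a\ne0$. This includes every simple Lie subalgebra of an algebraic associative algebra.*

(b) *The characteristic is $p>7$ and some $\operatorname{ad}a$ is algebraic, is not nilpotent, and has at most $(p+1)/2$ eigenvalues.*

*Proof.* If $\operatorname{ad}a$ is nilpotent in (a), apply Theorem 1. Otherwise let $L=\bigoplus L_\alpha$ be the decomposition into its $d$ generalized eigenspaces. The $L_\alpha$ with $\alpha\neq0$ generate a subalgebra that is an ideal, so they generate $L$. Their elements $v$ satisfy $(\operatorname{ad}v)^d=0$, because $\beta,\beta+\alpha,\dots,\beta+d\alpha$ are distinct. ∎

In characteristic $p$ a single Jordan element is not enough, as the Witt algebra shows. We do not decide whether it is enough for nondegenerate algebras.

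**Method.** Suppose $x^2=0$ in a ring $R$. Conjugation by a unit $u$, compressed to $xRx$, is a tensor of rank one with factors $xux$ and $xu^{-1}x$. This compression makes sense in an abstract Lie algebra. After proving Theorem 2 (§3), we show that it still has rank one (§§4–5). We then extract its factors coherently (§6) and use them as matrix coefficients to construct $R$ (§7).

## 2. Conventions and quoted results

Throughout, $F$ is infinite of characteristic $0$ or $p>7$. Associative algebras need not be unital. *Generic* means outside the zero set of a nonzero polynomial map. Finitely many generic conditions can be met simultaneously, and a polynomial map that vanishes generically is zero.

Put $k=F((t))$. For a vector space $V$, we write $V[[t]]$ and $V((t))$ for series with coefficients in $V$. If the constant terms of a family in $V[[t]]$ span $V$, then every element of $V[[t]]$ has the form $\sum_{j\geq 0}t^jw_j$ with each $w_j$ in the $F$-span of the family. We call this *successive approximation*.

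A *sandwich* is an element $s$ with $(\operatorname{ad}s)^2=0$. We use the following known results.

**(R1)** (Kostrikin [K].) A Lie algebra with a nonzero ad-nilpotent element, of index less than $p$ in characteristic $p$, has a nonzero Jordan element.

**(R2)** (Kostrikin–Zelmanov [KZ].) A Lie algebra generated by finitely many sandwiches is nilpotent.

**(R3)** ([FGG].) Let $x$ be a Jordan element and $X=\operatorname{ad}x$. Then $X^2(\operatorname{ad}a)X^2=0$, each $X^2a$ is a Jordan element, and $(\operatorname{ad}X^2a)^2=X^2(\operatorname{ad}a)^2X^2$. The space $L_x=L/\ker X^2$ is a Jordan algebra with
$$\bar a\circ\bar b=\tfrac12\overline{[[a,x],b]},\qquad U_{\bar a}\bar b=\tfrac14\overline{(\operatorname{ad}a)^2X^2b}.$$

**(R4)** If a nonzero Jordan element $y$ lies in $(\operatorname{ad}y)^2L$, then $L$ has a nontrivial grading $L_{-2}\oplus\dots\oplus L_2$ [DFGG]. A simple Lie algebra with such a grading satisfies the conclusion of Theorem 1 [Z2]. Zelmanov lists separately the Tits–Kantor–Koecher algebras of bilinear forms, which belong to our case 2 [Hen, §3].

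**(R5)** (Shirshov–Cohn; see [ZSSS].) The free unital Jordan algebra on two generators is the algebra of reversal-symmetric elements of the free unital associative algebra on those generators.

**(R6)** (Zelmanov [Z1].) A simple Jordan algebra is an Albert algebra or an algebra of a bilinear form, both of which are unital, or it is the algebra $H(A)$ of symmetric elements of a $*$-simple associative algebra $A$.

**(R7)** (Martindale's theorem and its version with involution; [M], [C], [BMM, Chapter 6].) Let $D$ be a simple algebra with centroid $F'$. Let $Q$ be its multiplier algebra, which is its symmetric Martindale ring of quotients. Suppose that a nonzero element of the free product $Q*_{F'}F'\langle X_1,X_2,\dots\rangle$ vanishes identically on $D$, or on $H(D)$ for an $F'$-linear involution. Then $D$ has a minimal one-sided ideal, and hence is von Neumann regular.

**(R8)** (Herstein [Her].) A noncentral Lie ideal of a simple algebra $R$ contains $[R,R]$. If $R$ has an involution and satisfies no polynomial identity, a Lie ideal of $K$ not contained in $Z(R)$ contains $[K,K]$.

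## 3. Simplicity of the Jordan algebra

For a Lie algebra $M$, let $M^\circ=M$ in characteristic zero, and let $M^\circ$ be the set of Jordan elements in characteristic $p$. Call $M$ *admissible* if $M^\circ$ generates it. For $a\in M^\circ$, the map $\exp(t\operatorname{ad}a)$ is an automorphism of $M[[t]]$.

From now on $L$ satisfies the hypotheses of Theorem 1. By (R1) it has a nonzero Jordan element. In characteristic $p$, the maps $\exp(\lambda\operatorname{ad}a)$ are automorphisms for the given generators $a$ and all $\lambda\in F$. Hence the span of the Jordan elements is an ideal. So in both cases $L^\circ$ spans $L$.

**Lemma 3.1.** (a) *In an admissible Lie algebra $M$, the ideal generated by the sandwiches is locally nilpotent.*

(b) *Every element of $L$ is the constant term of an element of $L[[t]]$ that is a $k$-linear combination of Jordan elements of $L((t))$.*

*Proof.* Let $\Sigma$ be the set of sandwiches, or the set of Jordan elements, of $M((t))$. Put $W=M[[t]]\cap\operatorname{span}_k\Sigma$. For $w\in W$ and $a\in M^\circ$, the element $t^{-1}(\exp(t\operatorname{ad}a)w-w)$ lies in $W$ and has constant term $[a,w(0)]$. So the constant terms of elements of $W$ form an ideal containing $\Sigma\cap M$. This gives (b). In the sandwich case $W$ is locally nilpotent by (R2), which gives (a). ∎

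In characteristic zero, (a) is due to Grishkov. A simple Lie algebra is not locally nilpotent, so $L$ has no nonzero sandwiches.

The Weisfeiler filtration of a subalgebra $P\subseteq L$ is defined by
$$P_{-1}=L,\qquad P_0=P,\qquad P_{j+1}=\{l\in P_j:[l,L]\subseteq P_j\}.$$
It satisfies $[P_i,P_j]\subseteq P_{i+j}$. If $P\ne L$, the ideal $\bigcap P_j$ is zero.

**Proposition 3.2.** *If $P$ is a proper subalgebra of $L$, then $P_2=0$.*

*Proof.* We first show that for each finitely generated subalgebra $M\subseteq L$ there is an $n$ such that
$$(\operatorname{ad}M)^rP_{j+n}\subseteq P_j\qquad\text{for all }r,j\ge0.\tag{1}$$

Lift the generators of $M$ as in Lemma 3.1(b). The lifts lie in a $k$-subalgebra $\mathbb M\subseteq L((t))$ generated by Jordan elements $y_1,\dots,y_m$. Filter the unital $k$-algebra generated by $\operatorname{ad}\mathbb M$ in $\operatorname{End}_kL((t))$ by the number of factors from $\operatorname{ad}\mathbb M$. The associated graded algebra is commutative, and $\mathbb M$ acts on it by derivations.

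The symbol $\eta$ of $y_i$ satisfies $\eta^3=0$. For any derivation $\partial$ this gives successively
$$\eta^2\partial\eta=0,\qquad\eta(\partial\eta)^3=0,\qquad(\partial\eta)^5=0.$$
By polarization, any product of five symbols from $[\mathbb M,y_i]$ vanishes. Since $\mathbb M=\sum_i(ky_i+[\mathbb M,y_i])$, the graded algebra vanishes in degrees above $n=6m$. Thus every product of operators from $\operatorname{ad}\mathbb M$ is a $k$-combination of products of at most $n$ of them, and it maps $P_{j+n}$ into $P_j((t))$. Applying this to products of the lifts and taking constant terms proves (1).

Now suppose $0\ne y\in P_2$. By simplicity there is a finitely generated subalgebra $M_0\ni y$ with $y\in\sum_{r\ge1}(\operatorname{ad}M_0)^ry$. Hence $y$ vanishes in every nilpotent quotient of $M_0$. Again by simplicity, there is a finitely generated admissible subalgebra $M\supseteq M_0$ in which the ideal generated by $y$ contains $M_0$. Put
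$$C_0=Fy,\qquad C_{j+1}=\operatorname{span}\{[c,[c,a]]:c\in C_j,\ a\in M\},$$
and let $I_j$ be the ideal of $M$ generated by $C_j$.

We have $C_j\subseteq P_{j+2}$, so $\bigcap I_j=0$ by (1). On the other hand, $I_j/I_{j+1}$ is locally nilpotent by Lemma 3.1(a). If $y\in I_j$, then $M_0\subseteq I_j$, so $M_0$ is nilpotent modulo $I_{j+1}$, and $y\in I_{j+1}$. Therefore $y\in\bigcap I_j$, a contradiction. ∎

For $C\subseteq L$ write $W_n(C)=\sum_{r=0}^n(\operatorname{ad}L)^r\operatorname{span}C$.

**Corollary 3.3.** *$W_3(c)=L$ for every $c\neq0$.*

*Proof.* Suppose a nonzero functional $\omega$ kills $W_3(c)$. Its coadjoint stabilizer $P=\{l:\omega([l,L])=0\}$ is a proper subalgebra containing $W_2(c)$. Hence $c\in P_2=0$. ∎

Fix a nonzero Jordan element $x$ and put $J=L_x$. Define an injection $\iota:J\to L$ by $\iota\bar a=-\frac12X^2a$. For $\lambda\in F$ and $b\in J$,
$$(\operatorname{ad}(\lambda x+\iota b))^2a=-2\,\iota(U_{\lambda+b}\,\bar a),\tag{2}$$
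where $\lambda+b$ lies in the unital hull $\hat J$. The term quadratic in $b$ comes from (R3). The mixed term follows from $X^2[[l,x],a]=-[X^2l,Xa]$, a consequence of $X^3[l,a]=0$. As $L$ has no nonzero sandwiches, (2) shows that $U_b\ne0$ for $b\ne0$.

**Proposition 3.4.** *For $C=Fx+\iota J$ we have $W_2(C)=L$.*

*Proof.* For $a\in L$ define $\sigma(a):J\to L/W_2(C)$ by $b\mapsto(\operatorname{ad}a)^3\iota b$. For $c\in C$ and $c_i=(\operatorname{ad}a)^ic$,
$$(\operatorname{ad}a)^3[c,c_1]=2[c_1,c_3]+[c,c_4]\in W_2(C).$$
So by (2), $\sigma(a)$ kills $U_h\bar a$ for all $h\in\hat J$.

Work in the free unital associative algebra on two generators, with reversal $*$, and write $\{w\}=w+w^*$. Let $z$ be a linear combination of the generators. Compute modulo the span of all $hzh$ with $h=h^*$. This span contains $\{hzh'\}$ for symmetric $h,h'$.

Taking $h=z^{i-1}$ and $h'=\{w\}$ gives $\{z^iw\}\equiv-\{wz^i\}$. The case $i=1$, used twice, gives $\{z^2w\}\equiv\{wz^2\}$. Together with the case $i=2$ this yields $\{z^2w\}\equiv\{wz^2\}\equiv0$. Expanding $\{hzh'\}$ for $h=\{w_1z^2\}$ and $h'=\{z^2w_2\}$ now gives $\{w_1z^5w_2\}\equiv0$.

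By (R5) we may specialize the generators to $\bar a,\bar e$, for any $a,e\in L$. Write $\sigma(e+sa)=\sum_{j=0}^3s^j\sigma_j$. For all words $w_1,w_2$,
$$\sigma(e+sa)\{w_1(\bar e+s\bar a)^5\bar e^{\,5j}w_2\}=0.$$
Taking the coefficient of $s^j$ and inducting on $j$, we see that $\sigma_j$ kills every $\{w_1\bar e^{\,5(j+1)}w_2\}$. In particular $\sigma(a)=\sigma_3$ kills $\bar e^{\,20}$. By polarization in $a$,
$$W_3(\iota(\bar e^{\,20}))\subseteq W_2(C).$$

By Corollary 3.3, it remains to show that $J$ is not nil of bounded index. Suppose $z^n=0$ identically, with $n\ge2$ minimal. Then the Jordan polynomial $f=\sum_iz^iwz^{n-1-i}$ vanishes on $J$. Writing $U_{b,c}=U_{b+c}-U_b-U_c$, we get
$$0=z^{n-1}f+fz^{n-1}=\sum_{i=0}^{n-1}U_{z^{n-1+i},\,z^{n-1-i}}\,w=2U_{z^{n-1}}w.$$
So $z^{n-1}=0$ identically, a contradiction. ∎

**Proof of Theorem 2.** Let $I$ be an ideal of $J$ and $0\ne d\in I$. Apply Proposition 3.4 to the Jordan element $y=\iota d$. By (2), $Fy+(\operatorname{ad}y)^2L\subseteq\iota I$, so $L=W_2(\iota I)$. By (R3), the image of $W_2(\iota I)$ in $J$ is spanned by $U_JI\subseteq I$. Hence $I=J$. Also $J^2\ne0$, since $U_b\neq0$ for $b\neq0$. ∎

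## 4. The Hermitian case

Replace $F$ by the centroid of $L$. Theorem 2 then applies to every scalar extension of $L$, so $J$ is central simple.

If $0\ne b=U_bh$ in $J$, then $\iota b\in(\operatorname{ad}\iota b)^2L$ by (2), and (R4) finishes the proof. **Assume from now on that $J$ has no such element.**

By (R6), $J=H(A)$ with $A$ $*$-simple. Either $A=D$ is simple, or $A=D\oplus D^{\rm op}$ with the exchange involution, in which case we identify $J$ with $D$. Let $F'$ be the centroid of $D$. Since $J$ is central, $F'=F$ unless $A=D$ has an involution of the second kind. In that case $F'/F$ is quadratic and $J\otimes F'=D$.

The algebra $D$ is not von Neumann regular, since otherwise $J$ would be. Let $Q$ be its multiplier algebra. By (R7):

> **(NG)** No nonzero generalized polynomial over $F'$ with coefficients in $Q$ vanishes identically on $J$.

Recall that the generalized polynomials $\sum q_0X_{i_1}q_1\cdots X_{i_n}q_n$ with a fixed sequence of variables form the space $Q^{\otimes(n+1)}$. We also apply (NG) coefficientwise to power series.

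For $0\ne e\in J$, let $A^{(e)}$ denote $A$ with the product $a\cdot b=aeb$. The next lemma uses a standard argument of Herstein.

**Lemma 4.1.** *The algebra $C=A^{(e)}$ is generated by $J$. Moreover $JeA=AeJ=A$, and $[C,C]\subseteq J+[J,J]$, with commutators taken in $C$.*

*Proof.* Let $B$ be the subalgebra generated by $J$. The commutator of a symmetric and a skew element is symmetric, so $[J,C]\subseteq J+[J,J]$. Hence $[B,C]\subseteq B$. For $h,h'\in J$ and $c\in C$,
$$[h,h']\cdot c=[h,h'\cdot c]-h'\cdot[h,c]\in B.$$
Commuting with $C$ shows that $B$ contains $Ae(heh'-h'eh)eA$. By (NG) this $*$-ideal is nonzero for some $h,h'$, so $B=A$.

Since $AeA=A$, it follows that $JeA=AeJ=A$. Finally, the identity $[a\cdot b,c]=[a,b\cdot c]+[b,c\cdot a]$ gives $[C,C]=[J,C]$. ∎

**Until the end of §6 we extend scalars to $F'$ and write $F$ for $F'$.** Thus $D$ is central simple, and either $J=D$, $A=D\oplus D^{\rm op}$, or $J=H(D)$, $A=D$. We have
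$$JdD=DdJ=D\qquad(0\ne d\in D).\tag{3}$$
For $J=H(D)$ this follows from Lemma 4.1, applied to nonzero elements of the form $dhd^*$ and $d^*hd$.

By (NG), we may identify a tensor $\sum p_i\otimes q_i\in Q\otimes Q$ with the map $b\mapsto\sum p_ibq_i$ on $J$. Let $\mathcal I\subseteq\mathcal E=\operatorname{End}_FJ$ be the span of the operators $b\mapsto aba^*$ for $a\in A$. Under our identification $\mathcal I\subseteq D\otimes D$. Put $V_{h,e}b=heb+beh$. Multiplication by $V_{h,e}$ on either side preserves $\mathcal I$.

**Lemma 4.2.** (a) *The algebra $\mathcal I$ is simple, and $J$ is an irreducible $\mathcal I$-module with commutant $F$.*

(b) *For each $0\neq e\in J$, the space $\mathcal I$ is spanned by the operators*
$$V_{h_1,e}\cdots V_{h_r,e}\,U_h\,V_{e,h_1'}\cdots V_{e,h_s'}\qquad(r,s\ge0;\ h,h_i,h'_j\in J).\tag{4}$$

*Proof.* (a) If $J=D$, then $\mathcal I=D\otimes D^{\rm op}$ is simple. Otherwise, decompose the simple algebra $\Omega=D\otimes D$ as $\Omega_0\oplus\Omega_1$, the symmetric and the antisymmetric tensors. Then $\mathcal I$ is a nonzero quotient of $\Omega_0$.

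Let $z\ne0$ lie in an ideal $I$ of $\Omega_0$. The identity $z(a\otimes b)z=z(b\otimes a)z$ would contradict (NG), on inserting a third variable between the tensor factors. So there is a nonzero $w\in z\Omega_1z$. From $\Omega=\Omega w\Omega$ we get
$$\Omega_0=\Omega_1w\Omega_0+\Omega_0w\Omega_1\subseteq I.$$
Hence $\mathcal I$ is simple.

Jordan multiplication operators multiply $\mathcal I$ into itself. Thus for $b\ne0$ the space $\mathcal Ib$ is an ideal of $J$, nonzero by (NG). So $J$ is irreducible. For the same reason, a map commuting with $\mathcal I$ lies in the centroid of $J$, which is $F$.

(b) Let $C=A^{(e)}$, with unital hull $\hat C$. In $\hat C\otimes\hat C$ put $\delta(a)=a\otimes1+1\otimes a$, and let $\mathcal C$ be the subalgebra generated by $\delta(J)$. It contains $\delta([C,C])$ by Lemma 4.1. It also contains $h\otimes h=\frac12(\delta(h)^2-\delta(h\cdot h))$ for $h\in J$.

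The map $\tau(a)=\delta(a)+\mathcal C$ therefore takes values in a right $\mathcal C$-module and vanishes on commutators. Direct expansion gives
$$\tau(a)(h\otimes h)-\tau(a\cdot h)\delta(h)+\tau(a\cdot h\cdot h)=0.$$
Replace $a$ by $c'\cdot a\cdot c$ and move $c'$ cyclically to the right. This gives
$$\tau(a\cdot d_1)(h\otimes h)-\tau(a\cdot d_2)\delta(h)+\tau(a\cdot d_3)=0$$
for all $(d_1,d_2,d_3)$ in the $A$-bimodule $A(e,ehe,ehehe)A$.

By (NG), applied to a Capelli polynomial, we can choose $h$ with $e,ehe,ehehe$ linearly independent. By the density theorem for the central simple algebra $D$, this bimodule is then $A\oplus A\oplus A$. Taking $d_1=d_2=0$ gives $\tau=0$.

Hence $\mathcal C$ contains all symmetric tensors in $C\otimes C$. Left and right multiplication by $\delta(h)$ correspond to composition with $V_{h,e}$ and $V_{e,h}$ respectively. So the span of (4) contains $\mathcal IU_{ehe}\mathcal I=\mathcal I$. ∎

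## 5. Compressed automorphisms have rank one

For $u\in\operatorname{End}L$ define $\Phi(u)\in\mathcal E$ by
$$\Phi(u)b=-\overline{u(\iota b)},$$
and extend $\Phi$ coefficientwise to series. By (R3) and (2),
$$\Phi(1)=\Phi(\operatorname{ad}a)=0,\qquad\Phi(\operatorname{ad}a\operatorname{ad}a')=U_{\bar a,\bar a'},\tag{5}$$
$$\Phi\big(u(\operatorname{ad}\iota b)^2v\big)=2\,\Phi(u)U_b\Phi(v).\tag{6}$$

Following Loos, call a pair $T,T'\in\mathcal E((t))$ *structural* if
$$TU_bT'=U_{Tb},\qquad T'U_bT=U_{T'b}\qquad(b\in J).$$
The pairs $(U_h,U_h)$ are structural, and structural pairs can be composed. By (5) and (6), $(\Phi(g),\Phi(g^{-1}))$ is structural for every automorphism $g\in(\operatorname{End}L)[[t]]$ of $L[[t]]$.

Since $U_b\ne0$ for $b\ne0$, the members of a structural pair have the same $t$-adic order. Dividing a nonzero pair by a power of $t$, we may assume that this order is zero.

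The algebra $\mathcal B=(\mathcal I\otimes\mathcal I^{\rm op})((t))$ acts on $\mathcal E((t))$ by left and right composition.

**Lemma 5.1.** *If $(T,T')$ is a nonzero structural pair, then $T\mathcal IT'\subseteq\mathcal I((t))$ and $\mathcal BT$ is a simple $\mathcal B$-module.*

*Proof.* Assume the order is zero. Choose $c\in J$ such that $e=T'c$ has $e(0)\ne0$. Linearizing the structural identities gives
$$TV_{h,e}=V_{Th,c}T,\qquad V_{e,h}T'=T'V_{c,Th}.$$
Hence $TmT'\in\mathcal I[[t]]$ for every operator $m$ of the form (4). By Lemma 4.2(b) and successive approximation, $T\mathcal IT'\subseteq\mathcal I[[t]]$. Likewise $T'\mathcal IT\subseteq\mathcal I[[t]]$.

Irreducibility of $J$ shows that $\mathcal BT\ne0$. Let $S\in\mathcal BT$ have order zero. Then $S\mathcal IT'\subseteq\mathcal I[[t]]$, and $S(0)\mathcal IT'(0)\ne0$ by irreducibility. Since $\mathcal I$ is simple, each $m\in\mathcal I$ is a convergent sum of terms $t^jm_1Sm_2T'm_3$, with $j\ge0$ and $m_i\in\mathcal I$. Multiplying on the right by $Tn$, where $n\in\mathcal I$, gives
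$$mTn\in(\mathcal I\otimes\mathcal I^{\rm op})[[t]]\,S.$$
Thus $\mathcal BT=\mathcal BS$. ∎

**Lemma 5.2.** *The $\mathcal B$-module $\mathcal I((t))$ is simple, and no other submodule of $\mathcal E((t))$ is isomorphic to it.*

*Proof.* Simplicity follows from that of $\mathcal I$ by successive approximation.

Restrict a homomorphism $\mathcal I((t))\to\mathcal E((t))$ to $\mathcal I$. Its coefficients are bimodule maps $f:\mathcal I\to\mathcal E$. For such an $f$, the rule $\sum m_ib_i\mapsto\sum f(m_i)b_i$ is a well-defined map on $J$, because
$$n\sum f(m_i)b_i=f(n)\sum m_ib_i\qquad(n\in\mathcal I).$$
This map commutes with $\mathcal I$, so $f$ is a scalar multiple of the inclusion. Hence the image of a nonzero homomorphism meets $\mathcal I((t))$ nontrivially, and by simplicity equals it. ∎

A *curve* is a Jordan element $y=y(t)$ of $L[[t]]$ with $\bar y\ne0$.

**Lemma 5.3.** *The coefficients of curves span $L$. Every nonzero $\iota b$ is the constant term of a curve.*

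*Proof.* Let $y\ne0$ be a Jordan element of $L[[t]]$ and let $n\geq1$. By simplicity there are $a_i\in L^\circ$ with $\overline{\operatorname{ad}a_1\cdots\operatorname{ad}a_r\,y}\ne0$. For generic $\lambda_i\in F$, the element $\prod_i\exp(\lambda_it^n\operatorname{ad}a_i)\,y$ is then a curve congruent to $y$ modulo $t^n$. Both claims now follow from Lemma 3.1(b) and (R3). ∎

**Proposition 5.4.** *Let $y_1,\dots,y_n$ be curves, $s\in F^n$, and $g=\prod_i\exp(s_i\operatorname{ad}y_i)$. Then there are $\varphi,\psi\in Q((t))$ with*
$$\Phi(g)=\varphi\otimes\psi,\qquad\Phi(g^{-1})=\psi\otimes\varphi.$$

*Proof.* **Step 1: $\mathcal B\Phi(g)\subseteq\mathcal I((t))$.** Write $T(s)=\Phi(g)$, a polynomial in $s$. By Lemma 5.1 the module $\sum_s\mathcal BT(s)$ is semisimple. It contains
$$\mathcal BT(1,0,\dots,0)=\mathcal BU_{\bar y_1}=\mathcal I((t)).$$
Let $\mathrm{pr}$ be a module projection onto $\mathcal I((t))$, and choose $\beta\in\mathcal B$ with $\beta U_{\bar y_1}\ne0$. The polynomial $\mathrm{pr}(\beta T(s))$ is nonzero. So for generic $s$ the simple module $\mathcal BT(s)$ is isomorphic to $\mathcal I((t))$, and equals it by Lemma 5.2. The inclusion follows for all $s$.

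Fix $s$, and put $T=\Phi(g)$ and $T'=\Phi(g^{-1})$. We may assume $T\ne0$. Step 1 also applies to $g^{-1}$, so $\mathcal BT=\mathcal BT'=\mathcal I((t))$. By Lemma 5.1,
$$T\mathcal I\subseteq T(\mathcal BT')\subseteq\mathcal I((t)).$$
In the same way $\mathcal IT$, $T'\mathcal I$ and $\mathcal IT'$ lie in $\mathcal I((t))$.

**Step 2: structural tensors have rank one.** Let $S=\sum p_i\otimes q_i$ and $S'=\sum p'_j\otimes q'_j$ be a nonzero structural pair in $(Q\otimes Q)((t))$. By (NG), the identity $SU_bS'c=U_{Sb}c$ gives
$$\sum_{i,j} p_i\otimes p'_j\otimes q'_j\otimes q_i=\sum_{i,j} p_i\otimes q_i\otimes p_j\otimes q_j.$$
Contracting the two middle factors with suitable functionals shows that $S=p\otimes q$. It then follows that $S'=q\otimes p$.

**Step 3: removing the outer factors.** Fix $h_0\in J$ with $T'U_{h_0}\ne0$, and let $h\in J$ be generic. By Steps 1 and 2,
$$T'U_{h_0}=p_0\otimes q_0,\qquad U_hT=p_h\otimes q_h,$$
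with nonzero factors in $D((t))$. The identity $U_hTU_bT'U_{h_0}=U_hU_{Tb}U_{h_0}$ reads
$$p_hbp_0\otimes q_0bq_h=hT(b)h_0\otimes h_0T(b)h.$$
So the linear maps $b\mapsto p_hbp_0$ and $b\mapsto hT(b)h_0$ are pointwise proportional over $k$. The first has rank at least two by (NG), so the factor of proportionality is independent of $b$. After rescaling $p_h$ and $q_h$,
$$p_hbp_0=hT(b)h_0,\qquad q_0bq_h=h_0T(b)h\qquad(b\in J).$$

The products $d'h$, with $d'\in D$ and $h$ generic, span $D$. Hence for each $d\in D$ there is an element $d\varphi\in D((t))$ such that
$$(d\varphi)\,bp_0=d\,T(b)h_0\qquad(b\in J).$$
It is unique by (NG), and its order is bounded below independently of $d$. Thus $\varphi$ is a Laurent series of right multipliers of $D$.

For $d_1=bp_0d'$ we have $(d\varphi)d_1=dd_2$, where $d_2=T(b)h_0d'$ is independent of $d$. By (3) and successive approximation, such a $d_2$ exists for every $d_1\in D$. So the coefficients of $\varphi$ are two-sided multipliers, that is, $\varphi\in Q((t))$.

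Symmetrically we obtain $\psi\in Q((t))$ with $q_h=\psi h$. Now $h(T(b)-\varphi b\psi)h=0$ for generic $h$, so $T=\varphi\otimes\psi$ by (NG). The same argument shows that $T'$ is a tensor, and Step 2 gives $T'=\psi\otimes\varphi$. ∎

## 6. Coherent factorization

Consider a list of curves $y_1(t_1),\dots,y_n(t_n)$, in distinct variables unless stated otherwise. Put $O=F[[t_1,\dots,t_n]]$ and let $E$ be its fraction field. Let $s_1,\dots,s_n$ be indeterminates, and put
$$g=\prod_i\exp(s_i\operatorname{ad}y_i),\qquad\ell=\sum_is_i\bar y_i.$$
Call the list *rich* if the $\bar y_i$ are not all proportional over $E$. By Lemma 5.3, every list is a sublist of a rich one.

A polynomial is *multi-affine* if it has degree at most one in each $s_i$. Say that a multi-affine vector $P$ *moves* if $P$ and $\partial P/\partial s_i$ are linearly independent over $E(s)$ for each $i$. We shall use the following observation:
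$$\text{if $P$ moves, $\kappa\in E(s)$ and $\kappa P$ is multi-affine, then $\kappa\in E$.}\tag{7}$$
Indeed, write $P=P_0+s_iP_1$. As $P_0$ and $P_1$ are independent, both $\kappa$ and $\kappa s_i$ are polynomials of degree at most one in $s_i$.

**Lemma 6.1.** *For a rich list there is a unique factorization $\Phi(g)=\varphi\otimes\psi$ in which $\varphi$ and $\psi$ are polynomials in $s$ with lowest homogeneous part $\ell$. Both factors are multi-affine and move. These statements also hold if some variables $t_i$ coincide. For distinct variables, $\varphi,\psi\in Q[[t_1,\dots,t_n]][s]$.*

*Proof.* Apply Proposition 5.4 to all specializations $s\in F^n$ and $t_i=\lambda_it$ with $\lambda_i\in F^\times$. It shows that the coefficients of $\Phi(g)$ lie in $Q\otimes Q$, and that the matrix of $\Phi(g)$ in a basis of $Q$ has rank one.

Over the factorial ring $E[s]$, write $\Phi(g)=f\,\varphi\otimes\psi$, where $\varphi$ and $\psi$ are primitive coordinate vectors. For the moment we allow infinitely many nonzero coordinates.

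Suppose $\varphi$ does not involve $s_i$. Choose $j$ with $\bar y_i,\bar y_j$ independent, and set all variables $s$ except $s_i,s_j$ to zero. At $s_i=0$ we have $\Phi(g)=s_j^2\,\bar y_j\otimes\bar y_j$. So the restriction of $\varphi$ is a multiple of $\bar y_j$. This contradicts $\Phi(g)=s_i^2\,\bar y_i\otimes\bar y_i$ at $s_j=0$. The same argument applies to $\psi$.

Since $\Phi(g)$ has degree at most two in each $s_i$, both factors have degree exactly one in each $s_i$, and $f\in E$. Being primitive, both factors move, and any polynomial factorization differs from this one by constants from $E$. By (5), the lowest homogeneous part of $\Phi(g)$ is $\ell\otimes\ell$. This gives the normalization and its uniqueness.

Now let the variables be distinct, and let $v$ be the Gauss valuation at a prime of the factorial ring $O$. Nonzero coordinates of $\bar y_1(t_1)$ and $\bar y_2(t_2)$ are coprime, so $v(\varphi),v(\psi)\le v(\ell)=0$. Also $v(\varphi)+v(\psi)\ge0$. Thus all coordinates lie in $O[s]$.

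Finally, $\varphi$ times a nonzero coordinate of $\psi$ has coefficients in $Q$. Series with coefficients in a vector space form a torsion-free $O[s]$-module. Applying this to the space of all coordinate vectors modulo $Q$ shows that $\varphi$ has coefficients in $Q$. The same holds for $\psi$. ∎

Let $\mathcal F$ be the free unital associative algebra on symbols $y^{[m]}$, where $y$ is a curve and $m\ge0$. Let $\mathfrak f\subseteq\mathcal F$ be the free Lie algebra on these symbols. Let $\Delta$ be the coproduct for which they are primitive, and $*$ the involution for which they are skew.

Sending $y^{[m]}$ to the coefficient of $t^m$ in $y$ defines a surjection $\pi:\mathfrak f\to L$ and an action of $\mathcal F$ on $L$. Thus $\Phi(u)$ is defined for $u\in\mathcal F$. For $z\in\mathfrak f$ write $\bar z=\overline{\pi z}$. To a list attach the element
$$w=\prod_i\big(1+s_i\hat y_i(t_i)\big),\qquad\text{where }\hat y(t)=\sum_my^{[m]}t^m.$$

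By uniqueness, the factorizations in Lemma 6.1 are compatible with passing to rich sublists. Two rich lists containing a given sublist can be merged along it, keeping their other variables disjoint. So the coefficient of $s_{i_1}\cdots s_{i_r}$ in $\varphi$ or $\psi$ depends only on the corresponding sublist and its variables. There are therefore linear maps $\varphi,\psi:\mathcal F\to Q$ with $\varphi(1)=\psi(1)=0$ and
$$\Phi(g)=\varphi(w)\otimes\psi(w)$$
for every list. Comparing multilinear coefficients gives
$$\Phi(u)=(\varphi\otimes\psi)\Delta u\qquad(u\in\mathcal F).\tag{8}$$

Let $N$ be the largest ideal of $\mathcal F$ killed by both $\varphi$ and $\psi$. We claim that
$$\hat y(t)^2\in N[[t]]\quad\text{for every curve }y.\tag{9}$$
Take a rich list containing two adjacent copies of $y$, with parameters $s,s'$, that stays rich when their $t$-variables are identified. By uniqueness, its factorization then becomes that of the list with a single copy of $y$ and parameter $s+s'$. The latter has no $ss'$ term, which proves (9).

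By (9), $\Delta(1+s\hat y+\frac12s^2\hat y^2)\equiv(1+s\hat y)\otimes(1+s\hat y)$ modulo $N\otimes\mathcal F+\mathcal F\otimes N$. So for two lists and $\Delta u=\sum u_1\otimes u_2$, equation (8) gives
$$\Phi(g\,u\,g')=\sum\varphi(wu_1w')\otimes\psi(wu_2w').\tag{10}$$

**Proposition 6.2.**

(a) *$\varphi(z)=\psi(z)=\bar z$ for $z\in\mathfrak f$.*

(b) *$\varphi(u^*)=-\psi(u)$ for $u\in\mathcal F$.*

(c) *If $z\in\mathfrak f$ and $\pi z=\iota b$, then there is $\lambda\in F$ such that for all $u,v\in\mathcal F$,*
$$\varphi(uzv)=\varphi(u)b\varphi(v)+\lambda\varphi(uv),\qquad\psi(uzv)=\psi(v)b\psi(u)-\lambda\psi(uv).$$
*If $z=y^{[0]}$ for a curve $y$, then $\lambda=0$.*

*Proof.* (a) This holds for the symbols by the normalization. Computing $\Phi(zy^{[m]})$ by both (5) and (8) gives
$$(\varphi(z)-\bar z)\otimes c+c\otimes(\psi(z)-\bar z)=0$$
for all $c$ in a spanning set of $J$. As $\dim J>1$, both differences vanish.

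(b) By Proposition 5.4 and specialization, $\Phi(g^{-1})=\psi(w)\otimes\varphi(w)$. The reversed list with parameters $-s_i$ gives the factorization $\varphi(w^*)\otimes\psi(w^*)$, whose factors have lowest part $-\ell$. Now use uniqueness.

(c) Take two rich lists in disjoint variables. Enlarge them so that, for some curves $y,y'$ forming a rich pair, the first list contains $y(t_1),y'(t_2)$ in this order and the second contains $y'(t_3),y(t_4)$ in this order. For $b\in J$ put
$$P=\varphi(w)b\varphi(w'),\qquad P'=\psi(w')b\psi(w).$$

First let $b$ be generic. By (NG), $P'\ne0$ and $P$ moves. Indeed, if $P$ and $\partial P/\partial s_i$ were dependent for every $b$, then
$$Pc\,\frac{\partial P}{\partial s_i}-\frac{\partial P}{\partial s_i}\,cP$$
would be a generalized identity in $b,c$. It is a nonzero generalized polynomial because $\varphi(w)$ and $\varphi(w')$ move. In the same way, $\bar y(t_1)b\bar y'(t_3)$ and $\bar y'(t_3)b\bar y(t_1)$ are independent.

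Let $z$ be the constant symbol of a curve with constant term $\iota b$. Then $z^2\in N$ by (9). Comparing (6) with (10) for $u=z^2$ gives
$$\varphi(wzw')\otimes\psi(wzw')=P\otimes P'.$$
Hence $\varphi(wzw')=\kappa P$ and $\psi(wzw')=\kappa^{-1}P'$, where $\kappa\in E$ by (7). In particular $\varphi(wz)=\varphi(zw')=0$. Extracting coefficients and renaming variables, we obtain
$$\varphi\big([\hat y(t_1),[z,\hat y'(t_3)]]\big)=\kappa\,\bar y(t_1)b\bar y'(t_3)+\kappa'\,\bar y'(t_3)b\bar y(t_1)$$
for some $\kappa'\in E$. By (a) and (5), the same formula holds with both coefficients equal to $1$. Thus $\kappa=1$.

Equation (10) for $u=z$ now gives
$$\Phi\big(g\operatorname{ad}(\iota b)\,g'\big)=P\otimes\psi(ww')+\varphi(ww')\otimes P'.\tag{11}$$
Both sides are linear in $b$, so (11) holds for all $b\in J$.

Now let $b$ and $z$ be arbitrary with $\pi z=\iota b$. Subtracting (11) from (10), we find
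$$\varphi(wzw')-P=\lambda\varphi(ww'),\qquad\psi(wzw')-P'=-\lambda\psi(ww'),$$
with $\lambda\in E$ by (7). Enlarging the lists does not change $\lambda$. Two pairs of lists in disjoint variables have a common enlargement, so $\lambda$ lies in $F$ and is independent of the lists. Taking coefficients gives the asserted formulas.

Finally, $\varphi(uz)=\lambda\varphi(u)$ for all $u$. So $z^2\in N$ forces $\lambda=0$. ∎

## 7. Construction of the associative algebra

We return to the situation before the extension of scalars in §4. From now on $\mathcal F$ and $\mathfrak f$ are the $F$-algebras on the symbols of curves defined over $F$.

If $A=D\oplus D^{\rm op}$, put $\chi=(\varphi,\psi)$. If $A=D$, put $\chi=\varphi$. In the latter case $\Phi(g)$ preserves $H(D)$. Hence $\psi(w)^*\otimes\varphi(w)^*$ is also a normalized factorization of $\Phi(g)$, and so $\psi(u)=\varphi(u)^*$.

In both cases $\chi$ maps $\mathcal F$ to the multiplier algebra of $A$. Proposition 6.2 and Lemma 5.3 give the following properties.

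* $\chi(1)=0$, $\chi(u^*)=-\chi(u)^*$, and $\chi(z)=\bar z$ for $z\in\mathfrak f$.
* For each $b\in J$ there is $z\in\mathfrak f$ with $\pi z=\iota b$ and $\chi(uzv)=\chi(u)b\chi(v)$ for all $u,v$.
* If $\pi z=0$, then $\chi(uzv)=\lambda\chi(uv)$ for a central multiplier $\lambda$.

Let $R^1$ be the quotient of $\mathcal F$ by the largest ideal killed by $\chi$. It inherits both $*$ and $\chi$. Let $\Lambda\subseteq R^1$ be the image of $\mathfrak f$, which consists of skew elements.

The kernel of $\mathfrak f\to\Lambda$ is mapped by $\pi$ to an ideal of $L$ contained in $\ker X^2$, hence to zero. So $\pi$ induces a surjection $\Lambda\to L$. By the third property, its kernel is central in $R^1$.

**Lemma 7.1.** *For each $\beta\in A$ there is a unique $\varepsilon(\beta)\in R^1$ with*
$$\chi(u\,\varepsilon(\beta)\,v)=\chi(u)\beta\chi(v)\qquad(u,v\in R^1).$$
*The map $\varepsilon$ is linear and injective, $\varepsilon(J)\subseteq\Lambda$, and*
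$$\varepsilon(\beta)^*=-\varepsilon(\beta^*),\qquad\varepsilon(\beta)\,r\,\varepsilon(\beta')=\varepsilon(\beta\chi(r)\beta').\tag{12}$$

*Proof.* Uniqueness follows from the definition of $R^1$. Existence holds for $\beta\in J$ by the second property. If $\varepsilon(\beta)$ and $\varepsilon(\beta')$ exist, then $\varepsilon(\beta)r\varepsilon(\beta')$ has the property defining $\varepsilon(\beta\chi(r)\beta')$. Taking $r=l\in\Lambda$ with $\bar l\ne0$, Lemma 4.1 gives existence for all $\beta$.

The formula for $*$ follows from uniqueness. If $\varepsilon(\beta)=0$, then $J\beta J=0$, so $\beta=0$ by (NG). ∎

**Lemma 7.2.** *The algebra $R=R^1\varepsilon(A)R^1$ is $*$-simple and satisfies no polynomial identity. Moreover,*
$$R=(F+\Lambda)\,\varepsilon(A)\,(F+\Lambda).$$

*Proof.* Let $r\ne0$ lie in a $*$-ideal $I$ of $R$. Choose $u,v$ with $\chi(urv)\ne0$. By (12), $I$ contains $\varepsilon(A\chi(urv)A)$. Since $A$ is $*$-simple, $I\supseteq\varepsilon(A)$. Using (12) again gives $I\supseteq R\varepsilon(A)R=R$.

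A multilinear identity $f$ of $R$, evaluated at elements $\varepsilon(\beta_i)l$, would give $f(\beta_1\bar l,\dots,\beta_n\bar l)=0$ for all $\beta_i\in A$. This contradicts (NG).

Put $Y=\varepsilon(A)(F+\Lambda)$. For $b\in J$ and $l\in\Lambda$, the element $\varepsilon(\beta)\big((\operatorname{ad}l)^3\varepsilon(b)\big)$ lies in $Y$. By (12), it is congruent to $3\varepsilon(\beta\bar lb)l^2$ modulo $Y$. By Lemma 4.1, $\varepsilon(A)l^2\subseteq Y$ for generic $l$, and hence for all $l$. By polarization, $Y$ is a right ideal of $R^1$. Applying $*$ shows that $(F+\Lambda)\varepsilon(A)$ is a left ideal, and the formula for $R$ follows. ∎

Let $K$ be the space of skew elements of $R$. Let $\Lambda_0\subseteq K$ be the ideal of $\Lambda$ generated by $\varepsilon(J)$. It maps onto $L$.

**Proposition 7.3.** *$\Lambda_0$ is a Lie ideal of $K$.*

*Proof.* The set $\{z\in\Lambda_0:[z,K]\subseteq\Lambda_0\}$ is an ideal of $\Lambda$. So it suffices to prove $[\varepsilon(J),K]\subseteq\Lambda_0$.

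Write $\operatorname{sk}r=r-r^*$. This operation commutes with bracketing by skew elements, and $\operatorname{sk}\varepsilon(A)\subseteq\varepsilon(J)$. By (12), $[\varepsilon(b),\varepsilon(\alpha)r]$ and $[\varepsilon(b),r\varepsilon(\alpha)]$ lie in $\varepsilon(A)$. In view of Lemma 7.2, it remains to show that
$$\kappa(b,l,\alpha,l')=[\varepsilon(b),\operatorname{sk}(l\,\varepsilon(\alpha)\,l')]+\Lambda_0\in K/\Lambda_0$$
vanishes for $b\in J$, $\alpha\in A$ and $l,l'\in\Lambda$.

Put
$$\theta(\alpha,l)=\operatorname{sk}(\varepsilon(\alpha)l)+\Lambda_0,\qquad N_l=\{\alpha\in A:\theta(\alpha,l)=0\}.$$
For $b\in J$ we have $\operatorname{sk}(\varepsilon(b)l)=[\varepsilon(b),l]\in\Lambda_0$. So $N_l\supseteq J$, and $N_l$ is $*$-stable. It also follows that $\operatorname{sk}(l\varepsilon(\alpha))+\Lambda_0=-\theta(\alpha^*,l)=\theta(\alpha,l)$.

Expanding by (12), we obtain
$$\begin{aligned}\kappa(b,l,\alpha,l')&=\theta(b\bar l\alpha,l')-\theta(\alpha\bar l'b,l)\\&=\big[[\varepsilon(b),l],\operatorname{sk}(\varepsilon(\alpha)l')\big]+\Lambda_0.\end{aligned}\tag{13}$$
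The last expression vanishes for $\alpha\in N_{l'}$. Moreover $\operatorname{sk}(l\varepsilon(\alpha)l')=\operatorname{sk}(l'\varepsilon(\alpha^*)l)$, so $\kappa$ also vanishes for $\alpha\in N_l$. Thus
$$\kappa(b,l,\alpha,l')=0\qquad\text{for }\alpha\in N_l+N_{l'}.\tag{14}$$

Taking $l'=l$ and $\alpha=b'\in J$ in (13) gives $b\bar lb'-b'\bar lb\in N_l$. By Lemma 4.1,
$$\alpha\bar l\beta-\beta\bar l\alpha\in N_l\qquad(\alpha,\beta\in A).$$
Hence, modulo $N_l+N_{l'}$ and for $c\in J$,
$$\alpha\bar lc\bar l'\beta\equiv\beta\bar l'\alpha\bar lc\equiv c\bar l\beta\bar l'\alpha\equiv\alpha\bar l'c\bar l\beta.$$
So $N_l+N_{l'}$ contains the $*$-ideal $A(\bar lc\bar l'-\bar l'c\bar l)A$. By (NG), for suitable $c$ and generic $(l,l')$ this ideal is nonzero, and so equals $A$. By (14), $\kappa$ vanishes for generic $(l,l')$. Since it is bilinear in $l,l'$, it vanishes identically. ∎

**Proof of Theorem 1.** The $*$-simple algebra $R$ is either simple or of the form $R_1\oplus R_1^{\rm op}$, with $R_1$ simple and the exchange involution. In the second case $K$ is isomorphic to $R_1$ as a Lie algebra.

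The Lie ideal $\Lambda_0$ is not central, since it maps onto $L$. By (R8), $\Lambda_0\supseteq[K,K]$. As $L$ is perfect and $[\Lambda_0,\Lambda_0]\subseteq[K,K]$, the map $[K,K]\to L$ is surjective. Its kernel is central in $R$. Conversely, every element of $[K,K]\cap Z(R)$ maps into $Z(L)=0$. Therefore
$$L\cong[K,K]/([K,K]\cap Z(R)).$$
This is case 2 if $R$ is simple, and case 1 for $R_1$ otherwise. ∎
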